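# Planar Vertex Cover has a kernel with $(2-\varepsilon)k$ vertices

Claude

*Autonomous unpublished manuscript*

**Abstract.** The Nemhauser–Trotter theorem of 1975 reduces Vertex Cover to instances with $2k$ vertices. It has been open whether the factor 2 is optimal on planar graphs. We prove that it is not. More strongly, for every $\eta>0$, a planar instance reduces in polynomial time to a planar instance with $\eta k+O_\eta(k-\mathrm{LP}+1)$ vertices, where LP is the fractional vertex cover number. As a consequence, for some $\varepsilon>0$, Planar Independent Set has no kernel with $(2+\varepsilon)k$ vertices unless P = NP.

## 1. Introduction

A *kernel* for a problem on planar graphs is a polynomial-time algorithm that, given $(G,k)$, either decides the instance or outputs an equivalent planar instance $(G',k')$ with $k'\le k$. Its size is $|V(G')|$.

**Previous results.** Much work on planar kernels seeks the optimal constant in a linear size bound. Examples are the upper bound of Kowalik, Pilipczuk and Suchan [12] and the lower bound of Kowalik and Mucha [11] for Connected Vertex Cover.

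For Vertex Cover itself, the theorem of Nemhauser and Trotter [17] gives $2k$ vertices, as observed by Chen, Kanj and Jia [4]. Later improvements affect only lower-order terms: $2k-c$ [21] and $2k-c\log k$ [14]; see the survey [8]. On general graphs the factor 2 is expected to be optimal, because it matches the approximation threshold [10, 18]. Planar graphs admit an approximation scheme [2], so that argument does not apply to them. Still, no smaller constant was known, and the planar question is recorded as open in [6].

The best lower bounds are due to Chen, Fernau, Kanj and Xia [3]. Unless P = NP, the constant is at least $4/3$ for Planar Vertex Cover and at least $2$ for Planar Independent Set.

**New results.**

**Theorem 1.** *There is $\varepsilon>0$ such that Planar Vertex Cover has a deterministic kernel with at most $(2-\varepsilon)k$ vertices.*

**Corollary 2.** *For the same $\varepsilon$, Planar Independent Set has no kernel with at most $(2+\varepsilon)k$ vertices unless P = NP.*

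In fact, the instances on which the Nemhauser–Trotter bound is nearly tight can be shrunk by an arbitrarily large factor. Let $\mathrm{LP}(G)$ be the fractional vertex cover number.

**Theorem 3.** *For every $\eta>0$ there are a constant $c$ and a polynomial-time algorithm that, given an instance $(G,k)$ of Planar Vertex Cover, decides it or outputs an equivalent planar instance with at most $\eta k+c\,(k-\mathrm{LP}(G)+1)$ vertices.*

Kratsch and Wahlström [13] give a randomized kernel of size polynomial in $k-\mathrm{LP}(G)$ for general graphs. It gives no saving when $k-\mathrm{LP}(G)$ is a small constant fraction of $k$, which is the range needed here.

Our $\varepsilon$ is extremely small, and we do not determine the optimal constant.

**Outline.** For a plane graph $G$, let $\mathrm{odd}(G)$ be the number of facial walks of odd length, summed over all components. Section 2 gives a vertex deletion rule with a size parameter $r$. A graph is *$r$-reduced* if the rule does not apply. Theorem 3 combines two independent results.

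**Theorem 4 (structure).** *For every $\eta>0$ there are $r,c$ such that every $r$-reduced subcubic plane graph $G$ with $n$ vertices, none isolated, satisfies*
$$\mathrm{odd}(G)\le \eta n+c\max\{1,\ n-2\alpha(G)\}.$$

**Theorem 5 (compression).** *For every $\eta>0$ there are a constant $c$ and a polynomial-time algorithm that turns a Vertex Cover instance on an $n$-vertex subcubic plane graph $G$ into an equivalent planar instance with at most $\eta n+c\,(\mathrm{odd}(G)+1)$ vertices.*

Theorem 5 re-encodes the whole instance. Its key step is that the optimum in a bipartite disk of perimeter $b$ can be verified in area $O(b^{1.9})$.

Several ideas are borrowed. Viewing Vertex Cover above a matching as a cut problem with forbidden pairs follows [13]. The strands and chords of Section 4 are a form of Postnikov's decorated permutations [20], the positroid rank formula of McAlmon and Oh [16], and unit-Monge distance compression [1]. We also use random sampling as in [5], breadth-first layering as in [2], and Sperner's lemma as in [19]. We prove what we need from all of these.

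**Standard facts.**

* **(F1)** Deleting an edge changes $\mathrm{odd}(G)$ by at most 2. Each closed side of an odd cycle contains an odd facial walk.
* **(F2)** [15] The vertices of an $n$-vertex planar graph of maximum degree at most 4 can be partitioned in polynomial time into $O(n/r+1)$ parts of size at most $r$, with $O(n/\sqrt r)$ edges between parts.
* **(F3)** [9] Replacing every crossing in a drawing of a graph by a fixed crossover gadget gives a planar graph and increases $\alpha$ by a fixed amount per crossing.

## 2. A deletion rule

Let $I$ be an independent set, and write $N_I(J)=N(J)\cap I$. A *circuit* for $I$ is an inclusion-minimal set $J\subseteq N(I)$ with $|N_I(J)|<|J|$. By Hall's theorem, such a minimal set satisfies

$$|N_I(J)|=|J|-1,\quad\text{and $J-v$ can be matched onto $N_I(J)$ for every $v\in J$.}\tag{1}$$

A circuit is *independent* if it is an independent set of the graph.

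**Lemma 6.** *If $v\in N(I)$ lies in no independent circuit for $I$, then $\alpha(G-v)=\alpha(G)$.*

*Proof.* Choose a maximum independent set $S$ with $J_0=S\cap N(I)$ as small as possible. Put $\mathrm{def}(J)=|J|-|N_I(J)|$. For $J\subsetneq J_0$, the set $(S\setminus N[I])\cup J\cup(I\setminus N(J))$ is independent. The choice of $S$ therefore gives $\mathrm{def}(J)<\mathrm{def}(J_0)$.

Suppose $v\in J_0$. By the defect form of Hall's theorem, some maximum matching from $J_0$ into $I$ avoids $v$. Let $A\subseteq J_0$ be the set it covers. Then $A+v$ cannot be matched into $I$, so it contains a circuit. This circuit contains $v$ and is independent, a contradiction. Hence $v\notin S$. ∎

A graph is *$r$-reduced* if Lemma 6 applies to no independent set $I$ with $|I|\le r$. For fixed $r$, a subcubic graph can be made $r$-reduced in polynomial time by exhaustive search and deletion.

**Lemma 7.** *Let $I$ be an independent set containing no isolated vertex. Suppose every vertex of $C=N(I)$ lies in an independent circuit. Then there are partitions $C=B_1\cup\dots\cup B_m$ and $I=I_1\cup\dots\cup I_m$ (some $I_j$ may be empty) such that:*

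* *$B_j$ is contained in an independent circuit $J_j$;*
* *$B_j$ is a minimal set having fewer than $|B_j|$ neighbours in $I\setminus(I_1\cup\dots\cup I_{j-1})$, and $I_j$ is the set of these neighbours.*

*In particular $m=|C|-|I|$, so $|N(I)|>|I|$ when $I\ne\emptyset$.*

*Proof.* Suppose $A=B_1\cup\dots\cup B_{j-1}\neq C$. Note that $N_I(A)=I_1\cup\dots\cup I_{j-1}$. Choose an independent circuit $J_j\not\subseteq A$. Its proper subset $J_j\cap A$ has at least $|J_j\cap A|$ neighbours in $N_I(A)$. So $J_j\setminus A$ has fewer than $|J_j\setminus A|$ neighbours in $I\setminus N_I(A)$. Let $B_j$ be a minimal subset with this property. As in (1), $|I_j|=|B_j|-1$. ∎

## 3. The structure theorem

The following lemma says that, seen from most vertices, a few disjoint connected sets in a planar graph look like parallel lines. In a graph of maximum degree at most 4, a ball of radius $d$ has at most $5^d$ vertices.

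**Lemma 8.** *For every $q\ge1$ there is $c_q$ with the following property. Let $\mathcal S$ be a family of disjoint connected vertex sets in a planar graph of maximum degree at most 4. There is a set $E$ of at most $c_q|\mathcal S|$ vertices such that, for all $x\notin E$ and $a\ge 0$, at most $2a$ members of $\mathcal S$ can be reached from $x$ by a walk of length at most $q$ that meets at most $a$ members.*

*Proof.* A *tripod* is a connected set of at most $3q$ vertices adjacent to three members of $\mathcal S$ that it does not meet. Let $\mathcal Y$ be a maximal family of disjoint tripods.

Keep each member of $\mathcal S$ independently with probability $1/2$. A tripod in $\mathcal Y$ *survives* if its three members are kept and no member it meets is kept. This has probability at least $2^{-3q-3}$. Contracting survivors and kept members gives a simple bipartite planar minor in which survivors have degree 3. So there are at most $2|\mathcal S|$ survivors, and $|\mathcal Y|\le 2^{3q+4}|\mathcal S|$. Let $E$ be the set of vertices within distance $3q$ of $\bigcup\mathcal Y$. It contains every tripod.

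Fix $x\notin E$. For a member $S$ within distance $q$ of $x$, let $a(S)\ge1$ be the least number of members met by a walk of length at most $q$ from $x$ to $S$. Suppose three members have the same value. Take optimal walks to them, each stopped on first reaching its target. No walk meets one of the other two targets, since that target would then have a smaller value. So the three walks, without their last vertices, form a tripod containing $x$. This is impossible. Hence each value is taken at most twice. ∎

**Proposition 9.** *Fix $K\ge1$. Let $H$ be a subcubic plane graph with vertex set $I\cup C$, where $I$ and $C=N(I)$ satisfy the hypotheses of Lemma 7. Let $Q\subseteq C$, and suppose that*
$$|C|\le r,\qquad m=|C|-|I|\le K\sqrt r,\qquad |Q|\le K\sqrt r.$$
*Suppose also that $|N(S)|>|S|$ for every nonempty independent $S\subseteq C\setminus Q$. Then $\mathrm{odd}(H)=o(r)$ as $r\to\infty$, uniformly in $H$.*

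*Proof.* Take $B_j,I_j,J_j$ from Lemma 7. Choose a *root* $\rho_j\in B_j$, and match $B_j-\rho_j$ onto $I_j$. Write $M(v)$ for the partner of a non-root $v\in C$.

Contract the matching edges. This gives a plane multigraph $D$ on $C$ of maximum degree at most 4. An edge of $H$ between $u$ and $M(v)$, where $u\ne v$, becomes an *arc* $u\to v$. An edge of $H$ inside $C$ is a *conflict*. The odd facial walks of $H$ correspond to the facial walks of $D$ that traverse an odd number of conflicts, and we call these odd too. Distances in $D$ use all edges and ignore directions.

**(a)** *Each $B_j$ is spanned by an arborescence $T_j$ directed away from $\rho_j$.*

Let $A$ be the set reachable from $\rho_j$ by arcs inside $B_j$. Its neighbours in $I_j$ lie in $M(A-\rho_j)$, so there are fewer than $|A|$ of them. By minimality, $A=B_j$.

**(b)** *Let $X_j$ be the set of vertices outside $J_j$ that receive an arc from $J_j$. Then $|X_j|<m$. Moreover, there are vertex-disjoint directed paths from roots to all vertices of $X_j$, each lying in $J_j$ except for its last vertex.*

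Roots receive no arcs, and $N_I(J_j)$ consists of the partners of the non-roots in $J_j\cup X_j$. By (1), $|X_j|$ is one less than the number of roots in $J_j$.

For the paths, match $N_I(J_j)$ into $J_j$. For a non-root $v\in J_j\cup X_j$, let $\pi(v)\in J_j$ be the vertex matched to $M(v)$. The map $\pi$ is injective and its image avoids $X_j$. Iterating it from the vertices of $X_j$ therefore gives disjoint sequences without repetitions, each ending at a root. Their reversals are the required paths.

Fix an integer $t\geq1$. Call a vertex of $D$ *bad* if it reaches both ends of some conflict by directed paths of length at most $t$.

**Claim 1.** *For fixed $t$, there are $o(r)$ bad vertices.*

Fix $0<\theta<1$. Let $W$ be a maximal set of bad vertices at pairwise distance greater than $2t$. There are at most $5^{2t}|W|$ bad vertices. It suffices to prove $|W|\le10\theta r+O(\sqrt r)$, with the implied constant depending only on $K,t,\theta$.

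Let $U_L$ be the set of vertices that have a bad descendant, possibly themselves, at most $L$ steps below them in their arborescence. A vertex of $J_j\cap U_L$ reaches both ends of a conflict in at most $L+t$ steps. Since $J_j$ is independent, this vertex is within distance $L+t$ of $X_j$. Thus

$$\sum_j|J_j\cap U_L|\le5^{L+t}m^2\le5^{L+t}K^2r.\tag{2}$$

Given $L$, define
$$\ell=\lceil5^{L+t}K^2/\theta^2\rceil,\qquad q=\ell+t,\qquad L'=L+\lceil5^qc_q/\theta\rceil.$$
Note that $t+1\le\theta\ell$. Iterate $L\mapsto L'$, starting from 0. Within $\lceil\theta^{-2}\rceil$ steps we find an $L$ with

$$|U_{L'}\setminus U_L|\le\theta^2r.\tag{3}$$

Fix this $L$. It is bounded in terms of $K,t,\theta$.

Let $\mathcal S$ consist of the vertex sets of the components of all the forests $T_j[U_{L'}]$. If the top vertex of a component is not a root, its nearest bad descendant is exactly $L'$ steps below it, so the component has more than $L'$ vertices. Hence $|\mathcal S|\le m+r/L'$.

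Take $E$ from Lemma 8. Discard from $W$ all vertices within distance $q$ of a root or of $E$. This discards at most $\theta r+O(\sqrt r)$ vertices.

For each remaining $u\in W\cap B_j$, choose $x_u\in X_j$ within distance $t$ of $u$. These vertices are distinct. Let $P_u\subseteq J_j$ consist of the $\ell$ vertices preceding $x_u$ on its path from (b). They exist because $u$ is far from all roots. For a fixed $j$, the sets $P_u$ are disjoint. Put $a_u=|P_u\cap U_{L'}|$.

From any $x\in P_u$ there is a walk to $u$ of length at most $q$ that meets at most $a_u+t+1\le a_u+\theta\ell$ members of $\mathcal S$. Distinct vertices $u$ with $x\in P_u$ lie in distinct sets $B_j$, hence in distinct members of $\mathcal S$. By Lemma 8, for every $a\ge0$,

$$\text{each vertex lies in at most $2(a+\theta\ell)$ sets $P_u$ with $a_u\le a$.}\tag{4}$$

Take $a=\theta\ell$. Since $|P_u|=\ell$, at most $4\theta r$ vertices $u$ have $a_u\le\theta\ell$.

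Now take $a=\ell$. Every vertex lies in at most $4\ell$ sets $P_u$, so (2) and (3) give
$$\sum_u a_u\le\sum_j|J_j\cap U_L|+4\ell\,|U_{L'}\setminus U_L|\le5\theta^2\ell r.$$
Thus at most $5\theta r$ vertices $u$ have $a_u>\theta\ell$. This proves Claim 1.

**Claim 2.** *Let $P$ be a connected induced subgraph of $D$ with at most $t$ vertices, none bad. Let $R$ consist of the vertices of $P$ that are roots, lie in $Q$, or have a neighbour outside $P$. Then $P$ has $O(|R|)$ odd faces, with an absolute implied constant.*

Directed reachability within $P$ has three properties.

1. No vertex reaches both ends of a conflict.
2. Every vertex is reachable from $R$, by (a).
3. Every vertex reaches $R$ or an end of a conflict. Otherwise the set $S$ that it reaches is an independent subset of $C\setminus Q$ with $N_H(S)=M(S)$, contrary to the hypothesis.

Choose a spanning forest of $P$ consisting of one arborescence starting at each vertex of $R$. By property 1, every conflict joins two different trees. Let $P'$ consist of this forest and the conflicts of $P$.

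Contracting the trees of $P'$ gives a loopless plane multigraph on $|R|$ vertices. A *digon* is a face that is an open disk bounded by two distinct edges. By Euler's formula, the other faces have total length $O(|R|)$. Call a face of $P'$ *plain* if it becomes a digon and is not incident with a vertex of $R$. At most $4|R|$ faces are incident with $R$, so the non-plain faces have $O(|R|)$ incidences with conflicts in total. They therefore contain $O(|R|)$ odd faces of $P$.

Consider a plain face $f$. It lies between two conflicts $e,e'$ joining the same two trees. These conflicts and the two tree paths between their ends form a cycle. The side of this cycle containing $f$ has in its interior only branches of the two trees, with no vertex of $R$ and no end of a conflict.

Suppose an arc $u\to v$ drawn in $f$ joins the two trees. Then the starting vertices of both trees reach $v$. By property 3, $v$ reaches the cycle. Every vertex on a path in an arborescence reaches an end of that path, so $v$ reaches an end of $e$ or $e'$. Both starting vertices reach this end, and one of them also reaches the other end. This contradicts property 1.

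So a facial walk of $P$ within $f$ changes trees exactly at conflicts, and it is even. This proves Claim 2.

Finally, use (F2) to split $D$ into connected parts of size at most $t$ by deleting $O(r/\sqrt t)$ edges. Each deletion changes the number of odd walks by at most 2. The two claims give
$$\mathrm{odd}(H)=O\big(r/\sqrt t+m+|Q|\big)+t\cdot o(r).$$
Since $t$ is arbitrary, the proposition follows. ∎

**Proof of Theorem 4.** Let $I^*$ be a maximum independent set, and put $\Delta=\max\{1,n-2\alpha(G)\}$. By (F2), partition $V(G)$ into $O(n/r+1)$ parts $V_i$ of size at most $r/3$. Let $e_i$ count the edges leaving $V_i$, so that $\sum e_i=O(n/\sqrt r)$.

Put $I^i=I^*\cap V_i$, $C^i=N(I^i)$ and $H_i=G[I^i\cup C^i]$. Let $Q_i$ be the set of vertices of $C^i$ with a neighbour outside $H_i$. Every vertex outside $I^*$ has a neighbour in $I^*$, so $V(H_i)$ and $V_i$ differ in at most $e_i$ vertices. Consequently $|Q_i|\le4e_i$, and by (F1),
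$$\mathrm{odd}(G)\le\sum_i\mathrm{odd}(H_i)+O(n/\sqrt r).$$

The numbers $m_i=|C^i|-|I^i|$ are nonnegative by Lemma 7, and their sum is at most $\Delta+O(n/\sqrt r)$. Each $H_i$ has $O(r)$ facial walks. Hence the parts with $m_i+|Q_i|>K\sqrt r$ contribute $O(\Delta\sqrt r+n/K)$ odd walks in total.

Every other $H_i$ satisfies the hypotheses of Proposition 9. The last hypothesis follows from Lemma 7 applied to $S$ in $G$, since $|S|\le r$. Given $\eta'>0$, each such part contributes at most $\eta'r$ once $r$ is large. Altogether,
$$\mathrm{odd}(G)=O\big(n/K+\eta'n+n/\sqrt r+r\Delta\big).$$
Choose $K$ large and $\eta'$ small, and then choose $r$ large. ∎

## 4. Verifying a bipartite disk in subquadratic area

A *system* consists of Boolean variables and constraints, together with a drawing of their incidence graph. Each constraint involves between one and three variables, and each variable occurs in at most four constraints. The *size* of a system is its number of variables, constraints and crossings.

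A *verifier* for a relation is a system drawn in a disk, with its input variables on the boundary, each occurring in one constraint. An assignment of the inputs must extend to a satisfying assignment exactly when the relation holds. Numbers are written in binary. We use three elementary facts.

* **(V1)** A relation checked by a circuit with $g$ gates, inputs and guessed bits has a verifier of size $O(g^2)$, with the inputs in any prescribed order. Use a variable for each wire, copy constraints for fan-out, and a straight-line drawing.
* **(V2)** Verifiers can be combined by sharing inputs along bundles of wires. Crossing bundles of widths $a$ and $a'$ adds $aa'$ to the size.
* **(V3)** Every plane graph has a *tour*: a simple closed curve that visits every vertex and crosses each edge at most twice. To get one, make the graph connected and walk around a spanning tree.

**Lemma 10.** *Let a digraph be drawn without crossings in a disk, with $b\geq1$ vertices, the ports, on the boundary. Suppose each port has degree at most 1. For $\xi\in\{0,1\}^b$, let $\kappa(\xi)$ be the minimum number of arcs from label 1 to label 0, over all 0/1 vertex labellings that equal $\xi$ on the ports. One can construct in polynomial time a verifier of size $O(b^{1.9})$ for the relation $\kappa(\xi)\le y$, where $0\le y\le b$, with the inputs $\xi_p$ in the order of the ports.*

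*Proof.* For bounded $b$, use a table. Otherwise number the ports clockwise by $\mathbb Z_b$, and let *gap* $i$ be a boundary point between ports $i$ and $i+1$.

**Step 1: cuts are pairings.** Consider directed curves through the interior of the disk that avoid the vertices. The *cost* of a curve is the number of times an arc crosses it from left to right. Let $d(i,j)$ be the least cost of a curve from gap $i$ to gap $j$. It is computable by shortest paths in the dual graph. It satisfies $d(i,i)=0$, the triangle inequality, and

$$d(p-1,p)+d(p,p-1)\le1.\tag{5}$$

If the straight chords $ij$ and $i'j'$ meet, then so do the corresponding optimal curves. Exchanging their tails gives

$$d(i,j')+d(i',j)\le d(i,j)+d(i',j').\tag{6}$$

Call gap $i$ a *source* if $(\xi_i,\xi_{i+1})=(0,1)$, and a *sink* if $(\xi_i,\xi_{i+1})=(1,0)$. Sources and sinks alternate. A *pairing* is a bijection from sources to sinks, viewed as a set of directed chords. Its cost is the sum of their $d$-values.

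We claim that $\kappa(\xi)$ is the least cost of a pairing, and that a noncrossing pairing attains it.

Given a labelling, take a thin neighbourhood of the vertices labelled 1, the arcs between them, and the boundary intervals between gaps $p-1$ and $p$ with $\xi_p=1$. Orient its frontier with the neighbourhood on the left. This gives disjoint curves whose total cost is the cut value. The non-closed curves define a noncrossing pairing of no greater cost.

Conversely, take optimal curves for a pairing, in general position. There is an integer function $h$ on their complement that drops by one across each curve from left to right and agrees with $\xi$ on the ports. Label a vertex 1 if $h\ge1$ there. Every arc from label 1 to label 0 crosses some curve from left to right. This proves the claim.

**Step 2: a short description of $d$.** Put
$$\delta(p,q)=d(p,q)+d(p-1,q-1)-d(p-1,q)-d(p,q-1).$$
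By (6), $\delta(p,q)\ge0$ for $p\ne q$. By (5), $\delta(p,p)\ge-1$. Also $\sum_q\delta(p,q)=0$. So for each $p$, at most one $q\ne p$ has $\delta(p,q)\neq0$, and then $\delta(p,q)=1$. In that case we draw a *strand* from port $p$ to port $q$.

By telescoping, if $(i,i']$ and $(j,j']$ are disjoint cyclic intervals of ports, then the number of strands from the first to the second is

$$d(i',j')+d(i,j)-d(i,j')-d(i',j).\tag{7}$$

In particular, exactly $2(d(i,j)+d(j,i))$ strands cross the chord $ij$.

The function $g_p(j)=d(p,j)-d(p-1,j)$ takes values in $\{-1,0,1\}$ and changes value at most twice as $j$ goes around the circle. For $0\le i,j<b$,

$$d(i,j)=\sum_{p=0}^{b-1}\big([p\le i]-[p\le j]\big)\,g_p(j),\tag{8}$$

where brackets denote indicators. Each term is computed from $(i,j)$ by a circuit with $O(\log b)$ gates.

**Step 3: most chords follow a fixed planar pattern.** Let $s=\lceil b^{1/7}\rceil$. Divide the gaps into $O(b/s^2)$ *sectors*, each of at most $s^2$ consecutive gaps. A port is *inside* a sector if both its adjacent gaps belong to it. Call a pair of distinct sectors *heavy* if

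* at least $s$ strands join ports inside one sector to ports inside the other, and
* some chord between the two sectors is crossed by fewer than $s$ strands.

This definition does not depend on $\xi$. Two heavy pairs on four distinct sectors cannot interleave, so the heavy pairs form an outerplanar graph.

Given $\xi$, take an optimal noncrossing pairing with as few chords between distinct sectors as possible. Suppose that $t\ge4s+2$ of its chords join sectors $A$ and $A'$. We show that this pair is heavy.

Let the ends of these chords be $i_1<\dots<i_t$ in $A$ and $j_1>\dots>j_t$ in $A'$. The sources and sinks strictly between $i_h$ and $i_{h+1}$ are paired among themselves, and likewise in $A'$. So the $t$ chords alternate in direction.

Consider three consecutive chords. By symmetry, suppose they are $i_h\to j_h$, $j_{h+1}\to i_{h+1}$ and $i_{h+2}\to j_{h+2}$. If no strand goes from $(i_h,i_{h+2}]$ to $(j_{h+2},j_h]$, then (7) gives
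$$d(i_h,j_h)+d(i_{h+2},j_{h+2})=d(i_h,j_{h+2})+d(i_{h+2},j_h).$$
The chord $i_h\to j_{h+2}$ crosses $j_{h+1}\to i_{h+1}$. By (6), we can replace the original three chords, at no extra cost, by
$$i_h\to i_{h+1},\qquad j_{h+1}\to j_{h+2},\qquad i_{h+2}\to j_h.$$
The new pairing is noncrossing and has fewer chords between sectors, a contradiction. Applying this for $h=1,3,5,\dots$ gives at least $\lfloor(t-1)/2\rfloor\ge s$ strands between $A$ and $A'$.

Next, some $h$ satisfies
$$\gamma:=(i_{h+1}-i_h)+(j_h-j_{h+1})\le 2s^2/(t-1)<s/2.$$
By symmetry, suppose the two chords are $i_h\to j_h$ and $j_{h+1}\to i_{h+1}$. Optimality and the triangle inequality give
$$d(i_h,j_h)+d(j_{h+1},i_{h+1})\le d(i_h,i_{h+1})+d(j_{h+1},j_h),$$
$$d(j_h,i_h)\le d(j_h,j_{h+1})+d(j_{h+1},i_{h+1})+d(i_{h+1},i_h).$$
Adding these and using (5) yields $d(i_h,j_h)+d(j_h,i_h)\le\gamma$. So fewer than $s$ strands cross $i_hj_h$, and the pair is heavy.

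Call a chord *exceptional* if it joins distinct sectors that do not form a heavy pair. A noncrossing pairing joins only $O(b/s^2)$ pairs of sectors. Our optimal pairing therefore has at most $R=O(b/s)$ exceptional chords.

**Step 4: the verifier.** At each gap, compute two flags, "unpaired source" and "unpaired sink". Send them inward along a radial column. To *consume* a flag means to require that it is on and pass it on switched off.

The columns first cross $R$ concentric rows. Each row carries either a guessed chord $(i,j)$ or an empty symbol, using $O(\log b)$ bits. Put a cell where a row meets column $p$. In a nonempty row, the cell consumes the source flag if $p=i$, consumes the sink flag if $p=j$, and computes the $p$th term of (8). Each cell needs $O(\log b)$ gates.

Inside the rows, put a module for each sector and for each heavy pair. A module guesses a set of chords within its sector, or between its two sectors. It consumes their flags and computes their total cost from hard-wired values of $d$. This needs $O(s^4\log b)$ gates. The flags of a sector pass through its own module and then through the modules of its heavy pairs, in cyclic order. At the end they must all be off. Since the heavy pairs form an outerplanar graph, these bundles can be drawn without crossings.

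Finally, a signed counter of $O(\log b)$ bits follows a tour through all cells and modules, adds up their costs, and is compared with $y$.

A satisfying assignment describes a pairing of cost at most $y$. Conversely, by Step 3, some optimal pairing can be described in this way. By (V1)–(V3), the size is
$$O\big((Rb+(b/s^2)s^8)\log^2b\big)=O(b^{13/7}\log^2b)=O(b^{1.9}).\qquad∎$$

A *piece* is a graph $H$ together with $b$ additional vertices $t_1,\dots,t_b$, its *ports*, each having a single neighbour, which lies in $H$. Its *loss function* is
$$\lambda(x)=\alpha(H)-\alpha\big(H-N(\{t_p:x_p=1\})\big)\in\{0,\dots,b\},\qquad x\in\{0,1\}^b.$$

**Lemma 11.** *Suppose a bipartite piece with $b\ge1$ ports is drawn without crossings in a disk, with its ports on the boundary. One can construct in polynomial time a verifier of size $O(b^{1.9})$ for $\lambda(x)\le y$, where $0\le y\le b$, with the inputs $x_p$ in the order of the ports.*

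*Proof.* Let $H^+$ be the piece including its ports, properly coloured black and white. Put $\phi(x)=\alpha(H^+-\{t_p:x_p=0\})$. Some maximum independent set contains all the ports present. Hence $\lambda(x)=\alpha(H)+\sum_p x_p-\phi(x)$.

Suppose a set $S$ of non-port vertices of one colour has $|N_{H^+}(S)|<|S|$, and take $S$ minimal. Then $N(S)$ can be matched into $S$. Deleting $N[S]$, including any ports in it, lowers $\phi(x)$ by exactly $|S|$ for every $x$. Repeat this while possible. By Hall's theorem and the Mendelsohn–Dulmage theorem, the remaining graph has a matching $M$ covering all its non-port vertices.

Up to an additive constant, $\phi(x)$ is the maximum of $|J|-e(J)$ over vertex sets $J$ of the remaining graph whose ports are exactly those with $x_p=1$. Here $e(J)$ counts the edges inside $J$. We have
$$|J|-e(J)=|M|+|J\setminus V(M)|-\#\{e\in M:e\cap J=\emptyset\}-\#\{e\notin M:e\subseteq J\}.$$

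Orient the edges of $M$ from white to black, and the other edges from black to white. Give label 1 to black vertices in $J$ and to white vertices outside $J$. The last two terms then count the arcs from label 1 to label 0. Also, $J\setminus V(M)$ consists of ports. Restoring the deleted ports as isolated vertices, we obtain
$$\lambda(x)=\kappa(\xi)+\sum_{p\in P_0}x_p-c_0.$$
Here $\xi_p$ is $x_p$ or $1-x_p$ according to the colour of $t_p$, and $P_0$ is the set of deleted or matched ports. Setting $x=0$ shows that $0\le c_0\le b$. Apply Lemma 10, and compute the sum by a counter running along the boundary, at extra size $O(b\log^2b)$. ∎

## 5. Cutting the sphere into disks of small perimeter

**Lemma 12.** *Let $\Gamma$ be a simple triangulation of the sphere with $n$ vertices. Let $Z\ne\emptyset$ be a vertex set and $w\ge3$ an integer. One can find in polynomial time a subgraph $F$ containing $Z$, with $O(n/w+w|Z|)$ vertices and edges, whose faces have length at most $30w$. At most $2|Z|$ of its faces are annuli, and all the others are open disks.*

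*Proof.* Take breadth-first levels from a vertex $o\in Z$. Choose a residue modulo $w$ such that the positive levels with this residue contain at most $n/w$ vertices in total.

For a chosen level $i$, a *pocket* is a face of the subgraph induced by levels $0,\dots,i$ that contains a vertex of $\Gamma$. Every vertex on its boundary has a neighbour beyond level $i$, so it lies in level $i$. Such a vertex is not a cutvertex of the induced subgraph. Hence the boundary is a cycle, which we call the *rim*.

Any two pockets are nested or disjoint, and distinct nested pockets have disjoint rims. The rims have total length at most $6n/w$. Call a pocket *short* if its rim has length at most $w$, and *long* otherwise. There are at most $6n/w^2$ long pockets.

**Erasing regions.** Group the short pockets that meet $Z$ according to their intersection with $Z$. These intersections form a laminar family, so there are at most $2|Z|$ groups. Each group is nested. Erase the following open regions:

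* every short pocket disjoint from $Z$;
* for every group with at least two members, the annulus between its outermost and innermost rims.

These regions avoid $Z$. The annuli are pairwise disjoint, and an erased pocket is either inside an annulus or disjoint from all of them. So the faces of the remaining graph $\Gamma'$ are these annuli, together with disks bounded by cycles of length at most $w$.

Let $F_0$ consist of $Z$ and all rims lying in $\Gamma'$ whose pockets are long, or are outermost or innermost in a group. It contains the rims of the annuli. It has $O(n/w)$ edges and $O(n/w^2+|Z|)$ components.

We claim that every vertex $v$ of $\Gamma'$ is within distance $w$ of $F_0$ in $\Gamma'$. Assume $v\notin F_0$. If $v$ lies in no pocket, follow its breadth-first path to $o$. Otherwise let $O$ be the smallest pocket containing $v$, and let $\Sigma$ be $O$ with all smaller pockets removed. All points of $\Sigma$ lie in the same pockets. Since $v$ is neither erased nor on the rim of an annulus, no point of the closure of $\Sigma$ is erased. So $O$ is long or innermost in its group, and its rim belongs to $F_0$. The breadth-first path from $v$ reaches this rim through $\Sigma$ in at most $w$ steps. This proves the claim.

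Within each component of $\Gamma'$, we can therefore join the components of $F_0$ one at a time by paths of length at most $2w+1$. The resulting graph $F$ has $O(n/w+w|Z|)$ edges. The annuli are faces of $F$. Every other face has its boundary in one component of $\Gamma'$, hence in one component of $F$, and so it is a disk.

**Splitting long faces.** Suppose a face of $F$ has length $b>30w$. Separate repeated vertices and edges on its boundary, so that it becomes a closed disk bounded by a cycle of length $b$. The graph $\Gamma'$ divides this disk into cells of length at most $w$.

Partition the boundary vertices into three paths of nearly equal size. Colour each vertex of the disk by a nearest path, which is within distance $w$. By Sperner's lemma, applied after triangulating the cells, some cell has vertices of all three colours. Add to $F$ the boundary of this cell and a shortest path from it to each of the three boundary paths.

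We have added a connected subgraph with at most $4w$ edges that meets all three boundary paths. So each resulting face is a disk of length at most $2b/3+9w$, and their total length is at most $b+8w$.

Consider the potential $\sum_f\max\{0,|f|-9w\}$, summed over the faces of $F$. If at most one new face is longer than $9w$, the potential drops by at least $b/3-9w\ge w$. Otherwise it drops by at least $(b-9w)-(b+8w-18w)=w$. Initially the potential is at most $2|E(F)|$. So repeated splitting terminates, and it increases the number of edges by only a constant factor. ∎

## 6. The compression theorem

**Proof of Theorem 5.** We may assume $n\geq4$. Extend $G$ to a simple triangulation $\Gamma$ on the same vertex set. Let $w$ and $N$ be constants, to be chosen later.

Let $Z\ne\emptyset$ contain a vertex of every odd facial walk of $G$. By (F2), we can enlarge $Z$ so that all components of $G-Z$ have at most $N$ vertices and
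$$|Z|\le\mathrm{odd}(G)+1+O(n/\sqrt N).$$
Take $F$ from Lemma 12, and call its vertices *terminals*.

**Pieces.** Subdivide twice every edge of $G$ that joins two terminals. Each such operation raises $\alpha$ by one. Draw the two new vertices inside one face of $F$, moving the edge slightly if it belongs to $F$. The terminals are now independent.

The vertices inside a face $f$ of $F$ form a piece, with one port for each edge to a terminal. Its number of ports $b_f$ satisfies
$$b_f\le100w,\qquad \sum_f b_f\le3|V(F)|.$$

If $f$ is a disk, its piece is bipartite. Indeed, by (F1), an odd cycle inside $f$ would force a vertex of $Z$ to lie in $f$. So Lemma 11 gives a verifier of size $O(b_f^{1.9})$ for its loss function.

If $f$ is an annulus, we tabulate its loss function by brute force, which is possible because the components of the piece have bounded size. By (V1), this gives a verifier of size $2^{O(w)}$.

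Form a plane network with a node for each terminal, a node for each piece that has a port, and an edge for each port. At a disk piece, the edges leave in the order of its ports. Give each terminal $v$ a variable $x_v$, meaning that $v$ is in the independent set, and the loss function $1-x_v$. The original question now has the form

$$\text{is there an $x$ with }\sum_i\lambda_i(x)\le T\,?\tag{9}$$

The sum is over all nodes, and $T$ is computable in polynomial time. If $T<0$, output a fixed no-instance.

**Adding the losses.** When a system is converted to a graph, violating a constraint will cost only a constant. A single violation, however, could conceal the entire loss of a piece. We handle this by counting losses in units larger than any single loss.

Let $B$ be the least power of two exceeding $100w$. Choose $q\ge0$ and $0\le z_0<B$ such that
$$T+z_0=qB+B-1.$$
Number the nodes $1,\dots,h$ along a tour of the network. Along the tour, pass numbers $z_i\in\{0,\dots,B-1\}$, starting with the hard-wired $z_0$. At node $i$, put a number $y_i$, a carry bit $\tau_i$, and verifiers for
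$$\lambda_i(x)\le y_i,\qquad z_{i-1}+y_i=z_i+B\tau_i.$$
Give every constraint of these verifiers weight 2. Add the constraint $\tau_i=0$ with weight 1.

We claim that (9) holds if and only if some assignment violates constraints of total weight at most $q$.

If (9) holds, take $y_i=\lambda_i(x)$ and satisfy all verifiers. The number of carries is $\lfloor(z_0+\sum_i\lambda_i(x))/B\rfloor\le q$.

Conversely, consider any assignment, and let $v_i$ be the weight violated at node $i$. Then
$$z_{i-1}+\lambda_i(x)\le z_i+Bv_i.$$
If the verifiers at node $i$ are satisfied, this holds because $v_i=\tau_i$. Otherwise $v_i\ge2$, while the left side is less than $2B$. If $\sum v_i\le q$, summing gives
$$z_0+\sum_i\lambda_i(x)\le B-1+Bq=T+z_0.$$
This proves the claim.

The adders, and the crossings needed to route the numbers $y_i$ and $z_i$, have total size $O(|V(F)|\log^2w)$. Also $\sum_f b_f^{1.9}=O(w^{0.9}|V(F)|)$. So the whole system has size

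$$\sigma=O(n/w^{0.1})+2^{O(w)}|Z|.\tag{10}$$

**Returning to a planar graph.** We use the standard graph of partial assignments [7]. List each constraint of weight 2 twice. Create a vertex for each satisfying assignment of each listed constraint, and join two vertices if they disagree on a variable. The independence number of this graph is the maximum satisfiable weight.

Draw its edges along the incidence graph of the system. Each incidence edge carries $O(1)$ of them, so there are $O(\sigma)$ vertices and crossings. By (F3), we obtain a planar graph with $O(\sigma)$ vertices whose independence number exceeds the maximum satisfiable weight by a known amount. This gives a planar Vertex Cover instance equivalent to (9).

All implied constants are absolute. By (10), choosing first $w$ and then $N$ large enough gives at most $\eta n+c(\mathrm{odd}(G)+1)$ vertices. ∎

## 7. Proofs of the main results

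**Proof of Theorem 3.** Put $\mu=k-\mathrm{LP}(G)$, and reject if $\mu<0$. The Nemhauser–Trotter reduction [17] takes an optimal half-integral fractional cover. It keeps the subgraph $G_0$ induced by the vertices of value $1/2$, and subtracts from $k$ the number of vertices of value 1. The resulting instance $(G_0,k_0)$ is equivalent to $(G,k)$. With $n_0=|V(G_0)|$,

$$\mathrm{LP}(G_0)=n_0/2,\qquad n_0=2k_0-2\mu\le2k-2\mu.\tag{11}$$

By LP duality, $G_0$ has a fractional perfect matching.

Fix an embedding. Repeatedly replace a vertex $v$ of degree at least 4 by a path $v'uv''$, giving two consecutive edges of $v$ to $v'$ and the rest to $v''$. This preserves planarity, adds two vertices, and raises $\alpha$ by one. It also preserves the existence of a fractional perfect matching: if the edges given to $v'$ have total weight $\beta$, give $v'u$ weight $1-\beta$ and $uv''$ weight $\beta$.

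We obtain a subcubic plane graph $G_1$ with $n_1\le13n_0\le26k$ vertices. The question is now whether $\alpha(G_1)\ge n_1/2-\mu$.

Apply Theorem 5 with $\eta_1=\eta/52$, obtaining a constant $c_1\geq1$. Apply Theorem 4 with $\eta_2=\eta_1/c_1$, obtaining $r$ and $c_2$.

Make $G_1$ $r$-reduced by deleting a set $Y$, using Lemma 6. Then delete the set $S$ of isolated vertices. Call the result $G_2$, with $n_2$ vertices. It is still $r$-reduced. Since $N_{G_1}(S)\subseteq Y$ and $G_1$ has a fractional perfect matching, $|S|\le|Y|$. The question becomes whether $\alpha(G_2)\ge n_1/2-\mu-|S|$. If the answer is yes, then
$$n_2-2\alpha(G_2)\le2\mu-|Y|+|S|\le2\mu.$$
By Theorem 4, we may therefore reject unless
$$\mathrm{odd}(G_2)\le\eta_2n_2+c_2(2\mu+1).$$
If we do not reject, Theorem 5 produces an equivalent planar instance with at most
$$2\eta_1n_2+c_1c_2(2\mu+1)+c_1\le\eta k+c(\mu+1)$$
vertices, for a suitable constant $c$. ∎

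**Proof of Theorem 1.** Take $c\ge1$ from Theorem 3 with $\eta=1/2$, and put $\varepsilon=1/(2c)$. If $k<4c$, solve the instance by brute force. If $\mu\ge k/(4c)$, output $(G_0,k_0)$, which has at most $(2-\varepsilon)k$ vertices by (11).

Otherwise Theorem 3 decides the instance or gives an equivalent one with at most $k/2+k/4+c\le k$ vertices. Its parameter can be capped at its number of vertices, and so at $k$. ∎

**Proof of Corollary 2.** This is the duality argument of [3]. Suppose such a kernel exists, and consider a Planar Vertex Cover instance with $n$ vertices. If $k\le(2+\varepsilon)n/4$, apply Theorem 1. Otherwise apply the assumed kernel to the equivalent Independent Set instance, whose parameter is $n-k<(2-\varepsilon)n/4$.

In either case the instance is decided, or at most $(1-\varepsilon^2/4)n$ vertices remain. Repeating this solves Planar Vertex Cover in polynomial time. That problem is NP-complete [9]. ∎
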